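\documentclass[journal,twoside]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amsfonts,amssymb,url}

\newcommand{\bldb}{\boldsymbol{b}}
\newcommand{\bldc}{\boldsymbol{c}}
\newcommand{\blde}{\boldsymbol{e}}
\newcommand{\bldg}{\boldsymbol{g}}
\newcommand{\bldm}{\boldsymbol{m}}
\newcommand{\bldu}{\boldsymbol{u}}
\newcommand{\bldv}{\boldsymbol{v}}
\newcommand{\bldw}{\boldsymbol{w}}
\newcommand{\bldx}{\boldsymbol{x}}
\newcommand{\bldy}{\boldsymbol{y}}
\newcommand{\bldz}{\boldsymbol{z}}
\newcommand{\bldzero}{\boldsymbol{0}}
\newcommand{\bH}{\boldsymbol{H}}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\ball}{\mathbb{B}}
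\newcommand{\E}{\mathbb{E}}
\newcommand{\width}{\mathsf{W}}
\newcommand{\noise}{\mathsf{T}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\define}{\stackrel{\mbox{\tiny $\triangle$}}{=}}
\newcommand{\ML}{\mathrm{ML}}
\newcommand{\CD}{\mathrm{CD}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On the Threshold of Linear and Semidefinite\\
Programming Decoding of Good Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
  A convex decoder maximizes the correlation with the received vector
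  over a convex set containing the code.  Linear-programming (LP)
  decoding, its versions with redundant checks or auxiliary variables,
  and semidefinite decoding are all of this kind.  It is shown that on
  the Gaussian channel no convex decoder of subexponential size
  reaches the maximum-likelihood threshold of any asymptotically good
  code, linear or not.  The loss in signal-to-noise ratio is at least
  a constant that depends only on the relative minimum distance.  For
  LP decoding of linear codes such a loss remains even if every dual
  codeword is used as a check.  The proof rests on a geometric
  theorem: a convex set with a small semidefinite description has
  larger Gaussian width, by a constant factor, than each of its large
  well-separated subsets.  It also follows that the Voronoi cells of
  all dense lattices need descriptions of exponential size.
\end{abstract}


\section{Introduction}

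\IEEEPARstart{L}{inear-programming} (LP) decoding \cite{FWK} replaces
the convex hull of a code by a larger polytope that is easier to
describe.  The extra vertices, known as pseudocodewords, account for
the whole difference between LP decoding and maximum-likelihood (ML)
decoding \cite{VK-long}.  One can tighten the polytope with redundant
parity checks, with auxiliary variables, or with semidefinite
constraints.  A basic question is how much tightening is needed before
the difference disappears.

Zumbr\"agel, Skachek, and Flanagan \cite{ZSF} studied this question at
high signal-to-noise ratio, where performance is governed by the
minimum pseudoweight.  They proved that for most linear codes no
number of redundant checks raises the minimum pseudoweight to the
minimum distance, and they identified special families for which it
can be done.  This leaves open whether a carefully chosen good code,
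with a carefully chosen relaxation, can perform as well as it does
under ML decoding.

For long codes the first measure of performance is the
\emph{threshold}, the noise level up to which decoding is reliable.
Upper bounds on the thresholds of LP decoding and of its
strengthenings are known for particular kinds of codes and
relaxations \cite{VK-threshold, BA, GL}.  The arguments use the check
degrees or the expansion of a Tanner graph.

This paper settles the threshold question on the additive white
Gaussian noise channel (AWGNC) for all good codes and all relaxations
of subexponential size.  Consider any binary code of length $n$ and
minimum distance at least $\delta n$, and any linear or semidefinite
relaxation of size $2^{o(n)}$.  We show that if the relaxation decodes
reliably when the noise has standard deviation $\sigma$, then ML
decoding is still reliable at $(1+\gamma)\sigma$, where $\gamma>0$
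depends only on $\delta$.  The conclusion persists up to size $2^{cn}$
for some $c=c(\delta,\sigma)>0$.  This is optimal up to the value of
$c$, since a list of the codewords gives an exact linear program.  No
linearity, sparsity, or symmetry is assumed, and the same result holds
for spherical codes and lattices.

The paper is organized as follows.  Section~\ref{sec:settings} defines
convex decoders and their thresholds, collects standard tools, and
reviews related work.  Section~\ref{sec:orthogonal} shows that a small
relaxation cannot have many nearly optimal points that are also nearly
orthogonal.  Section~\ref{sec:width} applies this repeatedly to bound
the Gaussian width of a relaxation of a separated set.  The results on
decoding are derived in Section~\ref{sec:thresholds}, and
Section~\ref{sec:polytopes} gives consequences for polytopes and
lattices.


\section{General Settings}\label{sec:settings}

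We write $\|\cdot\|$ for the Euclidean norm on $\rr^n$ and $\ball$ for
the closed unit ball.  The symbol $\bldg$ always denotes a standard
Gaussian vector in $\rr^n$.  Matrices are real, $\|A\|_F$ is the
Frobenius norm, and $A\succeq0$ means that $A$ is symmetric and
positive semidefinite (PSD).

A \emph{code} is a set $\cC\subset\rr^n$ with at least two points and
with minimum Euclidean distance $\Delta>0$.  Binary codes are regarded
as subsets of $\{\pm1\}^n$ through $0\mapsto1$, $1\mapsto-1$, so that
minimum Hamming distance $d$ corresponds to $\Delta=2\sqrt d$.  When
$\bldc\in\cC$ is sent over the AWGNC at \emph{noise level} $\sigma$,
the received vector is $\bldy=\bldc+\sigma\bldg$.

\subsection{Convex decoding}

\begin{definition}
  Let $s\ge1$.  A convex set $\cK\subseteq\rr^n$ \emph{has size $s$}
  if
  \[ \cK=\{\bldx \mid \exists\,\bldu:\ (\bldx,\bldu)\in\cL,\
  F(\bldx,\bldu)\succeq0\}\:, \]
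  where $\cL$ is an affine subspace of some $\rr^n\times\rr^p$ and $F$
  is an affine map into the symmetric matrices of order at most $s$.
\end{definition}

Auxiliary variables and equations are not counted, and the
coefficients are arbitrary real numbers.  A system of $s$ linear
inequalities is the case of diagonal $F$.  Size is preserved by affine
images and preimages, and sizes add under intersection.  The ball
$\ball$ has size $n+1$, by Schur complements.

If all codewords have the same norm, ML decoding maximizes
$\ip{\bldy}{\bldx}$ over $\bldx\in\cC$.  A \emph{relaxation} of $\cC$
is a convex set $\cK\supseteq\cC$, and the associated \emph{convex
  decoder} maximizes $\ip{\bldy}{\bldx}$ over $\bldx\in\cK$.  We say
that the convex decoder \emph{succeeds} if the transmitted codeword is
one of the maximizers.  We say that ML decoding \emph{fails} if the
transmitted codeword is not the unique codeword nearest to $\bldy$.
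Thus ties are always counted in favor of the convex decoder.

\begin{example}
  Let $\bH$ be a parity-check matrix of a binary linear code.  For
  each row take the convex hull of the words satisfying that check,
  and let $\cP(\bH)\subseteq[-1,1]^n$ be the intersection of these
  hulls.  This is the fundamental polytope, and its convex decoder is
  the LP decoder of \cite{FWK}.  Relaxations built from trellises or
  from Tanner graphs with hidden variables are further examples, as
  are the Sherali--Adams and Lasserre hierarchies.
\end{example}

\subsection{Decision regions and thresholds}

The \emph{Voronoi cell} of $\bldc\in\cC$, translated to the origin, is
\[ \cV(\bldc)\define\{\bldz \mid \ip{\bldz}{\bldv}\le\|\bldv\|^2/2
\text{ for all }\bldv\in\cC-\bldc\}\:. \]
It is convex and contains $\bldzero$ in its interior, so the failure
probability of ML decoding is nondecreasing in $\sigma$.  The
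\emph{decision region} of a convex decoder at $\bldc$ is the set of
noise vectors $\bldz$ for which it succeeds on input $\bldc+\bldz$.
This is a convex subset of $\cV(\bldc)$.

Consider a family of codes and relaxations with $n\to\infty$, and let
the transmitted codeword be uniformly distributed.  The threshold
$\sigma_{\ML}$ is the supremum of the noise levels at which the ML
failure probability tends to $0$.  The threshold $\sigma_{\CD}$ is the
supremum of the noise levels at which the success probability of the
convex decoder tends to $1$.  An empty supremum is taken to be $0$.  A
family of binary codes is \emph{asymptotically good} if its rate and
its relative distance $d/n$ are bounded away from zero.  In that case
$0<\sigma_{\ML}<\infty$, by the union bound and the converse to the
channel coding theorem.

\subsection{Basic Tools}

The \emph{support function} and the \emph{Gaussian width} of a
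nonempty bounded set $\cK$ are
\[ h_{\cK}(\bldy)\define\sup_{\bldx\in\cK}\ip{\bldy}{\bldx}\:,\qquad
\width(\cK)\define\E\,h_{\cK}(\bldg)\:. \]
If $\cK\subseteq L\ball$, then $h_{\cK}$ is $L$-Lipschitz.  A set is
\emph{$\delta$-separated} if distinct points of it are at distance at
least $\delta$.

We use two classical facts (see \cite{LT}).  The first is
\emph{Gaussian concentration}: if $f$ is $L$-Lipschitz and $t\ge0$,
then
\begin{equation}\label{eq:concentration}
  \Pr[f(\bldg)-\E f(\bldg)\ge t]\le e^{-t^2/(2L^2)}\:,
\end{equation}
and the same holds for $-f$.  The second is \emph{Sudakov's
  inequality}: there is an absolute constant $c_0>0$ such that every
nonempty finite $\delta$-separated set $\cR$ satisfies
\begin{equation}\label{eq:sudakov}
  \width(\cR)\ge c_0\,\delta\sqrt{\ln|\cR|}\:.
\end{equation}

The next lemma is a form of the factorization theorem of
\cite{Yannakakis, FMPTW, GPT}.

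\begin{lemma}\label{lemma:duality}
  Let $\cK$ be nonempty and have size $s$.
  \begin{enumerate}
  \item[(a)] There are nonzero PSD matrices $B(\bldx)$, $\bldx\in\cK$,
    of a common order at most $s+1$, such that every affine function
    $f$ that is nonnegative on $\cK$ is given there by
    $f(\bldx)=\tr(AB(\bldx))$ for some $A\succeq0$.
  \item[(b)] The set $\{(\bldy,t)\mid\ip{\bldy}{\bldx}\le t
    \text{ for all }\bldx\in\cK\}$ has size $s+1$.
  \end{enumerate}
\end{lemma}

\begin{IEEEproof}
  Take a relative interior point of the set of feasible pairs
  $(\bldx,\bldu)$.  The kernel of $F$ at this point lies in the kernel
  of $F$ at every feasible pair.  Replace $\cL$ by the affine hull of
  the feasible pairs, and restrict $F$ to the orthogonal complement of
  that kernel.  The feasible set is unchanged, and $F$ is now positive
  definite at some point of $\cL$.

  By strong semidefinite duality, an affine function $f$ is
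  nonnegative on $\cK$ if and only if
  $f(\bldx)=\tr(AF(\bldx,\bldu))+a$ identically on $\cL$, for some
  $A\succeq0$ and $a\ge0$.  We absorb $a$ into $A$ by appending a
  diagonal entry $1$ to $F$.  For (a), let $B(\bldx)=F(\bldx,\bldu)$
  with any feasible $\bldu$.  For (b), take
  $f=t-\ip{\bldy}{\cdot}$.  The identity on $\cL$ is then a system of
  linear equations in $(\bldy,t,A)$.
\end{IEEEproof}

By part (b), the decision regions of a relaxation of size $s$ have
size $s+1$.

\subsection{Related Work}

Kashyap \cite{Kashyap} proved that linear codes whose convex hull is a
fundamental polytope cannot be asymptotically good.  Vontobel and
Koetter \cite{VK-threshold} bounded the LP threshold in terms of the
check degrees.  On the binary symmetric channel (BSC), Bazzi and Audah
\cite{BA} gave conditions on a family of Tanner graphs under which
redundant checks do not change the LP threshold.  Ghazi and Lee
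\cite{GL} proved limits for the Sherali--Adams and Lasserre
hierarchies on random low-density parity-check codes.

In the other direction, Feldman and Stein \cite{FS} showed that LP
decoding of expander codes approaches the capacity of symmetric
channels with bounded log-likelihood ratios.  The relative distance
guaranteed for these codes tends to zero with the gap to capacity.
Example~\ref{exa:product} shows that our theorem also needs an
assumption on the distance.\smallskip

Superpolynomial size bounds for arbitrary linear and semidefinite
descriptions of explicit polytopes were obtained in \cite{FMPTW} and
\cite{LRS}, respectively.  Recent exponential or nearly exponential
semidefinite bounds include those for perfect matchings \cite{OpenAI}
and for constraint satisfaction \cite{KL}.  See also \cite{BI}, whose
full text was not available to us.  To prove such a size bound one may
choose the objective function adversarially.  A threshold bound must
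instead deal with the objective functions that the channel typically
produces, and here it must do so for an arbitrary code.\smallskip

Several ideas in our proof come from elsewhere.  Kothari and Lin
\cite{KL} apply noise to one side of a PSD factorization and write the
result as a square that is nearly of low degree.
Lemma~\ref{lemma:smoothing} is a variant of their Lemma~3.3 which
applies only to strong noise but has no logarithmic loss.  We prove it
directly and claim no priority for it.  The test functional in
Proposition~\ref{prop:orthogonal} is an instance of pseudo-calibration
\cite{BHKKMP}.  Lemma~\ref{lemma:drift} uses F\"ollmer's drift (see
\cite{Lehec}), in the spirit of Eldan's approximation of a measure by
a mixture of shifted Gaussians \cite{Eldan}.  The main new step is the
descent in Lemma~\ref{lemma:descent}, which removes the need for any
assumption on the code other than its distance.


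\section{Nearly Orthogonal Optimizers}\label{sec:orthogonal}

In this section we show that among many nearly optimal points of a
small relaxation, correlated pairs cannot be too rare.  We start with
two lemmas on PSD matrices.

\begin{lemma}\label{lemma:one_bit}
  Let $0<\rho<1$ and $\theta=\sqrt2\,\rho$, and let $A_0,A_1$ be
  symmetric matrices with $A_0\pm A_1\succeq0$.  Then there is a PSD
  matrix $G$ of twice their order such that
  \[ \begin{bmatrix}I&\pm\theta I\end{bmatrix}G
  \begin{bmatrix}I\\ \pm\theta I\end{bmatrix}=A_0\pm\rho A_1 \]
  and $\|G\|_F^2\le\|A_0\|_F^2+\|A_1\|_F^2$.
\end{lemma}

\begin{IEEEproof}
  By adding a small multiple of $I$ to $A_0$ and passing to a limit,
  we may assume that $A_\pm\define A_0\pm\rho A_1$ are positive
  definite.  The hypothesis gives
  $k^{-1}A_-\preceq A_+\preceq kA_-$ with $k=(1+\rho)/(1-\rho)$.  The
  matrix
  \[ U=A_-^{-1/2}\big(A_-^{1/2}A_+A_-^{1/2}\big)^{1/2}A_-^{-1/2}\:, \]
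  familiar from optimal transport between Gaussian measures, is
  positive definite and satisfies $UA_-U=A_+$.  If $U\bldv=t\bldv$,
  then $\bldv^TA_+\bldv=t^2\,\bldv^TA_-\bldv$.  So the eigenvalues of
  $U$ lie in $[k^{-1},k]$, and the symmetric matrix
  $L=(U-I)(U+I)^{-1}$ has operator norm at most $\rho$.

  Let $P=(I+U)A_-(I+U)/4$.  Then $(I\pm L)P(I\pm L)=A_\pm$, that is,
  \[ P+LPL=A_0\:,\qquad PL+LP=\rho A_1\:. \]
  The first equation gives $\|P\|_F\le\|A_0\|_F$, as both summands are
  PSD.  Since $\tr(PLPL)\ge0$, the second gives
  $2\|PL\|_F^2\le\rho^2\|A_1\|_F^2$.  Also
  $\|LPL\|_F\le\rho\|PL\|_F$.  Now put
  \[ G=\begin{bmatrix}I\\ L/\theta\end{bmatrix}P
  \begin{bmatrix}I&L/\theta\end{bmatrix}. \]
  This matrix is PSD and satisfies the required identity, and
  $\|G\|_F^2\le\|A_0\|_F^2+(\frac12+\frac18)\|A_1\|_F^2$.
\end{IEEEproof}

A matrix-valued function on $\{\pm1\}^M$ has a Fourier expansion
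$A(\omega)=\sum_S\hat A(S)\,\omega_S$, where $S\subseteq\{1,\dots,M\}$
and $\omega_S=\prod_{i\in S}\omega_i$.  For uniform $\omega$ we set
\[ \|A\|_2^2\define\E\|A(\omega)\|_F^2=\sum_S\|\hat A(S)\|_F^2\:. \]
The noise operator $\noise_\rho$ multiplies $\hat A(S)$ by
$\rho^{|S|}$.

\begin{lemma}\label{lemma:smoothing}
  Let $0<\rho\le1/3$, let $D$ be a positive integer, and let $A$ be a
  PSD-valued function on $\{\pm1\}^M$.  Then there is a PSD-valued
  function $Q$ of degree at most $2D$ with
  \[ \|\noise_\rho A-Q\|_2^2\le2^{-D}e^{16\rho^4M}\|A\|_2^2\:. \]
\end{lemma}

\begin{IEEEproof}
  Let $\theta=\sqrt2\,\rho$.  We first show by induction on $M$ that
  there is a PSD block matrix $G=(G_{S,S'})$ with $\|G\|_F\le\|A\|_2$
  and
  \begin{equation}\label{eq:gram}
    \noise_\rho A(\omega)=\sum_{S,S'}\theta^{|S|+|S'|}
    \omega_S\,\omega_{S'}\,G_{S,S'}\:.
  \end{equation}
  The case $M=0$ is trivial.  For $M\ge1$ and each
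  $\omega'\in\{\pm1\}^{M-1}$, apply Lemma~\ref{lemma:one_bit} with
  $A_0\pm A_1=A(\omega',\pm1)$, and call the resulting matrix
  $A'(\omega')$.  Then $\|A'\|_2\le\|A\|_2$ and
  \[ \noise_\rho A(\omega',\pm1)=
  \begin{bmatrix}I&\pm\theta I\end{bmatrix}\noise_\rho A'(\omega')
  \begin{bmatrix}I\\ \pm\theta I\end{bmatrix}. \]
  The induction hypothesis for $A'$ yields \eqref{eq:gram}.

  Let $Q$ be the part of \eqref{eq:gram} with $|S|,|S'|\le D$.  It is
  PSD-valued, because it comes from a principal submatrix of $G$.  The
  Fourier coefficient of $\noise_\rho A-Q$ at a set $V$ involves only
  pairs with symmetric difference $S\triangle S'=V$ and with
  $|S|+|S'|>D$.  The sum of $\theta^{2(|S|+|S'|)}$ over these pairs is
  at most
  \begin{multline*}
    2^{-D}\sum_{S\triangle S'=V}(4\rho^2)^{|S|+|S'|}\\
    =2^{-D}(8\rho^2)^{|V|}(1+16\rho^4)^{M-|V|}
    \le2^{-D}e^{16\rho^4M}.
  \end{multline*}
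  By the Cauchy--Schwarz inequality, the squared norm of that
  coefficient is at most this quantity times
  $\sum_{S\triangle S'=V}\|G_{S,S'}\|_F^2$.  Summing over $V$ proves
  the lemma.
\end{IEEEproof}

\begin{proposition}\label{prop:orthogonal}
  For every $a\in(0,1]$ there are $\eta\in(0,a]$ and $\Lambda_0$ with
  the following property.  Let $\Lambda\ge\Lambda_0$, let
  $\cK\subseteq2\ball$ have size $s$ with $\ln(s+2)\le\eta\Lambda^2$,
  and let $\bldz\in\rr^n$.  Let $X,X'$ be independent samples from a
  distribution on finitely many points $\bldx\in\cK$, each of which
  satisfies
  \[ \|\bldx\|\ge a\quad\text{and}\quad
  \ip{\bldz}{\bldx}\ge\E\,h_{\cK}(\bldz+\bldg)-\Lambda\:. \]
  Then
  \[ \Pr\big[\,|\ip{X}{X'}|>\eta\,\big]>e^{-\Lambda^2/100}\:. \]
\end{proposition}

\begin{IEEEproof}
  For a small constant $\rho\in(0,1/3]$ put
  \[ M=\Big\lceil\frac{36\Lambda^2}{a^2\rho^2}\Big\rceil,\quad
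  D=\lceil50\rho^4M\rceil,\quad N=\sum_{\ell\le2D}\binom M\ell. \]
  For large $\Lambda$, the bound $N\le(eM/(2D))^{2D}$ gives
  $\ln N=O(\rho^2\ln(1/\rho)\Lambda^2/a^2)$ with an absolute implied
  constant.  We can therefore fix $\rho=\rho(a)$ so that
  $N\le e^{\Lambda^2/100}$ for all large $\Lambda$.  Let
  $\eta=a^2\rho^4$, and suppose that the conclusion fails.

  \emph{Step 1: a factorization on the cube.}  Let
  $\bldu_1,\dots,\bldu_M$ be independent standard Gaussian vectors,
  and let $\omega$ be independent of them and uniform on $\{\pm1\}^M$.
  The vector $\bldy(\omega)=\bldz+M^{-1/2}\sum_i\omega_i\bldu_i$ has
  the law of $\bldz+\bldg$.  With $H=\E\,h_{\cK}(\bldz+\bldg)$, define
  \[ f(\omega,\bldx)\define H+\Lambda-\ip{\bldy(\omega)}{\bldx}\:. \]
  For $\bldx$ in the support of $X$, this is a Gaussian variable with
  mean in $[\Lambda,2\Lambda]$ and variance at most $4$.  Hence
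  $\E f^4\le(3\Lambda)^4$ for large $\Lambda$.

  Let $\chi(\omega)$ be the indicator of the event
  $h_{\cK}(\bldy(\omega))>H+\Lambda$.  By \eqref{eq:concentration},
  $\E\chi\le e^{-\Lambda^2/8}$.  If $\chi(\omega)=0$, then
  $f(\omega,\cdot)$ is nonnegative on $\cK$.  So
  Lemma~\ref{lemma:duality} gives PSD matrices with
  \begin{equation}\label{eq:factor}
    f(\omega,\bldx)=\tr(A(\omega)B(\bldx))+\chi(\omega)f(\omega,\bldx)\:,
  \end{equation}
  where $A(\omega)=0$ if $\chi(\omega)=1$.  We take $A(\omega)$ of
  least norm, so that it depends measurably on the $\bldu_i$.  The
  matrices $B(\bldx)$ do not depend on the $\bldu_i$.

  Restrict to the range of $\bar B=\E B(X)$, and replace $B$ by
  $\bar B^{-1/2}B\bar B^{-1/2}$ and $A$ by $\bar B^{1/2}A\bar B^{1/2}$.
  This preserves \eqref{eq:factor} on the support of $X$, and makes
  $\E B(X)$ the identity matrix of some order $r\le s+1\le
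  e^{\rho^4M}$.  Now
  $\|A(\omega)\|_F\le\tr A(\omega)\le\E_X|f(\omega,X)|$, and so
  \begin{equation}\label{eq:norm_A}
    \E_{\bldu}\|A\|_2^2\le9\Lambda^2\:.
  \end{equation}
  Let $Y,Y'$ be independent copies of $X$ conditioned on
  $\tr B(X)\le2r$.  This event has probability at least $1/2$, so
  \begin{equation}\label{eq:overlap}
    \Pr\big[\,|\ip{Y}{Y'}|>\eta\,\big]\le4e^{-\Lambda^2/100}\le4/N\:.
  \end{equation}

  \emph{Step 2: a test functional.}  Let $\psi(\bldx)\in\{\pm1\}^M$ be
  the vector of signs of the numbers $\ip{\bldu_i}{\bldx}$.  For a
  real function $\Phi(\omega,\bldx)$ with Fourier coefficients
  $\hat\Phi(S,\bldx)$ in the variable $\omega$, define
  \[ \Psi(\Phi)\define\E_{\bldu}\,\E_Y\sum_{|S|\le2D}
  \hat\Phi(S,Y)\,\psi_S(Y)\:. \]
  Since $f$ has degree one in $\omega$, we have
  \begin{equation}\label{eq:negative}
    \Psi(\noise_\rho f)\le2\Lambda-\rho\,a\sqrt{2M/\pi}\le-2\Lambda\:.
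  \end{equation}
  Let $Q$ be given by Lemma~\ref{lemma:smoothing}, and put
  $Z=\noise_\rho A-Q$.  By \eqref{eq:factor},
  \begin{equation}\label{eq:three_terms}
    \noise_\rho f=\tr(QB)+\tr(ZB)+\noise_\rho(\chi f)\:.
  \end{equation}

  \emph{Step 3: the three terms.}  The function $Q$ is PSD-valued and
  has degree at most $2D$.  Therefore
  \[ \Psi(\tr(QB))=\E\tr\big(Q(\psi(Y))B(Y)\big)\ge0\:. \]

  For the second term, the Cauchy--Schwarz inequality gives
  $\Psi(\tr(ZB))^2\le\Gamma\cdot\E_{\bldu}\|Z\|_2^2$, where
  \begin{align*}
    \Gamma&=\E_{\bldu}\sum_{|S|\le2D}\big\|\E_Y[\psi_S(Y)B(Y)]\big\|_F^2\\
    &=\E_{Y,Y'}\Big[\tr(B(Y)B(Y'))\sum_{|S|\le2D}q(Y,Y')^{|S|}\Big].
  \end{align*}
  Here $q(Y,Y')=\E_{\bldu}[\psi_1(Y)\psi_1(Y')]$, which by Sheppard's
  formula equals $\frac2\pi\arcsin\frac{\ip{Y}{Y'}}{\|Y\|\|Y'\|}$.  If
  $|\ip{Y}{Y'}|\le\eta$, then $|q|\le\eta/a^2=\rho^4$, and the inner
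  sum is at most $e^{\rho^4M}$.  In any case it is at most $N$.  The
  trace lies in $[0,4r^2]$, so \eqref{eq:overlap} gives
  \[ \Gamma\le4r^2(e^{\rho^4M}+4)\le20e^{3\rho^4M}\:. \]
  Lemma~\ref{lemma:smoothing} and \eqref{eq:norm_A} give
  $\E_{\bldu}\|Z\|_2^2\le9\Lambda^2e^{-18\rho^4M}$.  Thus
  $\Psi(\tr(ZB))\to0$ as $\Lambda\to\infty$.

  For the third term, the Cauchy--Schwarz inequality and Parseval's
  identity give
  \begin{align*}
    |\Psi(\noise_\rho(\chi f))|&\le\sqrt N\,(\E f^4)^{1/4}(\E\chi)^{1/4}\\
    &\le3\Lambda\,e^{\Lambda^2/200-\Lambda^2/32}\:,
  \end{align*}
  which also tends to $0$.  Hence \eqref{eq:three_terms} contradicts
  \eqref{eq:negative} once $\Lambda$ is large in terms of $a$.
\end{IEEEproof}


\section{Relaxations of Separated Sets}\label{sec:width}

The nearly optimal points of a separated set need not be nearly
orthogonal.  In this section we turn their correlations to our
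advantage.  If a small relaxation is almost exact on a separated set,
we find a subset of smaller radius on which it is again almost exact.
Since this cannot go on forever, no such relaxation exists.  The
following notion of almost exactness is the one that survives the
passage to a subset.

\begin{definition}
  Let $\cK\subseteq\ball$ have size $s$.  A nonempty finite set
  $\cR\subseteq\cK$ is \emph{$\epsilon$-tight} in $\cK$ if
  \begin{equation}\label{eq:tight_size}
    \ln(s+2)\le\epsilon\,\width(\cR)^2
  \end{equation}
  and there is a vector $\bldw\in\rr^n$ with
  \begin{equation}\label{eq:tight}
    \E\,h_{\cK}(\bldw+\bldg)\le\min_{\bldx\in\cR}\ip{\bldw}{\bldx}
    +(1+\epsilon)\width(\cR)\:.
  \end{equation}
\end{definition}

By \eqref{eq:tight_size}, a tight set has $\width(\cR)^2\ge1/\epsilon$
and hence at least two points.

The smaller set will be chosen near a maximizer of
$\ip{\bldg}{\cdot}$, so it will depend on the noise.  The next lemma
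shows that a fixed part of the noise remains almost Gaussian after we
condition on this maximizer.

\begin{lemma}\label{lemma:drift}
  For $\delta,\kappa\in(0,1]$ there is $\tau_0>0$ with the following
  property.  Let $\cR\subseteq\ball$ be $\delta$-separated with
  $W=\width(\cR)>0$, and let $(\bldb_t)_{0\le t\le1}$ be a standard
  Brownian motion in $\rr^n$.  Then there are a number
  $\tau\in[\tau_0,1]$ and a random point $X\in\cR$, conditionally
  independent of the Brownian path given $\bldb_1$, such that:
  \begin{enumerate}
  \item[(a)] $\Pr[\ip{\bldb_1}{X}=h_{\cR}(\bldb_1)]\ge0.99$.
  \item[(b)] There is a decomposition
    $\bldb_1=\bldv+\sqrt\tau\,\bldg'+\blde$, where $\bldg'$ is
    standard Gaussian and independent of $(X,\bldv)$, and
    $\Pr[\,\|\blde\|\le\kappa\tau W]\ge0.99$.
  \end{enumerate}
\end{lemma}

\begin{IEEEproof}
  Let $\beta=200W/\delta^2$.  Given the path, choose $X=\bldx$ with
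  probability $p_{\bldx}(\bldb_1)$, where
  \[ p_{\bldx}(\bldy)\define e^{\beta\ip{\bldy}{\bldx}}\Big/
  \sum_{\bldx'\in\cR}e^{\beta\ip{\bldy}{\bldx'}}\:. \]
  Gaussian integration by parts gives
  \begin{align*}
    W\ge\E\ip{\bldb_1}{X}
    &=\frac\beta2\,\E\sum_{\bldx,\bldx'}p_{\bldx}p_{\bldx'}
    \|\bldx-\bldx'\|^2\\
    &\ge100\,W\big(1-\E\max_{\bldx}p_{\bldx}\big)\:,
  \end{align*}
  with all $p_{\bldx}$ evaluated at $\bldb_1$.  The largest
  $p_{\bldx}$ belongs to a maximizer of $\ip{\bldb_1}{\cdot}$, so (a)
  follows.

  For (b), put
  $p_{\bldx,t}(\bldy)=\E\,p_{\bldx}(\bldy+\sqrt{1-t}\,\bldg)$ and
  $\bldu_t=\nabla\ln p_{X,t}(\bldb_t)$.  Given $X=\bldx$, the law of
  the path has density proportional to $p_{\bldx}(\bldb_1)$ with
  respect to Wiener measure.  By Girsanov's theorem,
  \[ \tilde{\bldb}_t\define\bldb_t-\int_0^t\bldu_{t'}\,dt' \]
  is a standard Brownian motion for the filtration $(\mathcal F_t)$
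  generated by $X$ and the path up to time $t$.  Differentiating
  $p_{\bldx,t}$ under the expectation shows that
  $\bldu_t=\E[\nabla\ln p_X(\bldb_1)\mid\mathcal F_t]$.  So $\bldu_t$
  is a martingale, and $\|\bldu_t\|\le2\beta$.

  Let $\xi=\kappa\delta^2/120000$, $J=\lceil\xi^{-2}\rceil$, and
  $t_j=1-\xi^j$.  Martingale increments are orthogonal, so some $j$
  with $0\le j<J$ satisfies
  \[ \E\|\bldu_{t_{j+1}}-\bldu_{t_j}\|^2\le4\beta^2\xi^2\:. \]
  The same bound then holds with any $t\in[t_j,t_{j+1}]$ in place of
  $t_{j+1}$.  Take $\tau=\xi^j$ and $\tau_0=\xi^J$, and set
  \begin{gather*}
    \bldv=\bldb_{t_j}+\tau\bldu_{t_j}\:,\qquad
    \bldg'=(\tilde{\bldb}_1-\tilde{\bldb}_{t_j})/\sqrt\tau\:,\\
    \blde=\int_{t_j}^1(\bldu_t-\bldu_{t_j})\,dt\:.
  \end{gather*}
  The vector $\bldg'$ is standard Gaussian and independent of
  $\mathcal F_{t_j}$.  Splitting the integral at $t_{j+1}$ gives
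  \[ \E\|\blde\|\le\tau\cdot2\beta\xi+\xi\tau\cdot4\beta
  =\kappa\tau W/100\:, \]
  and Markov's inequality completes the proof.
\end{IEEEproof}

We write $\rad(\cR)$ for the radius of the smallest closed ball
containing $\cR$.  The center of this ball lies in $\conv(\cR)$.

\begin{lemma}\label{lemma:descent}
  For every $\delta\in(0,1]$ there is $\eta>0$ such that for every
  $\epsilon>0$ there is $\epsilon'>0$ with the following property.  If
  a $\delta$-separated set $\cR$ is $\epsilon'$-tight in
  $\cK\subseteq\ball$, then some $\cR'\subseteq\cR$ is
  $\epsilon$-tight in $\cK$ and satisfies
  \[ \rad(\cR')^2\le\rad(\cR)^2-\eta^2\:. \]
\end{lemma}

\begin{IEEEproof}
  Take $\eta\le\delta/4$ from Proposition~\ref{prop:orthogonal} with
  $a=\delta/4$.  Let $W=\width(\cR)$, and apply
  Lemma~\ref{lemma:drift} with
  $\kappa=\min\{1/2,(c_0\delta\epsilon/60)^2\}$.  Put
  \[ \vartheta\define\kappa\tau\:,\qquad
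  \Lambda\define2\sqrt\vartheta\,W\:. \]
  The number $\vartheta$ is bounded below in terms of $\delta$ and
  $\epsilon$ alone.  Hence, as $\epsilon'\to0$, inequality
  \eqref{eq:tight_size} for $\cR$ gives $W\to\infty$,
  $\Lambda\to\infty$, and $\ln(s+2)=o(\Lambda^2)$.  All asymptotic
  statements in this proof refer to this limit and are uniform in $n$,
  $\cK$, and $\cR$.

  Let $\bldm$ and $r\in[\delta/2,1]$ be the center and radius of the
  smallest ball containing $\cR$.  For $\bldx\in\cR$, let $\cN(\bldx)$
  be the union of the three closed balls of radius
  $\sqrt{r^2-\eta^2}$ centered at $\bldm$ and at
  $\bldm\pm\eta(\bldx-\bldm)$.  A point $\bldx'\in\cR$ belongs to
  $\cN(\bldx)$ whenever
  \begin{equation}\label{eq:neighbor}
    \|\bldx'-\bldm\|<\delta/4\quad\text{or}\quad
    |\ip{\bldx'-\bldm}{\bldx-\bldm}|>\eta\:.
  \end{equation}
  In the first case this holds because $\delta^2/16\le r^2-\eta^2$.
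  In the second case the squared distance from $\bldx'$ to one of the
  centers is at most $r^2-2\eta^2+\eta^2r^2\le r^2-\eta^2$.

  Let $\bldw$ be a vector for which $\cR$ satisfies \eqref{eq:tight}
  with $\epsilon'$.  Define
  \begin{gather*}
    \bldy=\bldw+\bldb_1\:,\quad\bldy_1=\bldw+\bldb_{1-\vartheta}\:,\quad
    \bldy_2=\bldy-\bldy_1\:,\\
    H=\E\,h_{\cK}(\bldy)\:,\qquad H_1=\E[h_{\cK}(\bldy)\mid\bldy_1]\:.
  \end{gather*}
  The vector $\bldy_2$ is independent of $\bldy_1$ and has the law of
  $\sqrt\vartheta\,\bldg$.  Consider the set of nearly optimal points
  \[ \cS\define\{\bldx\in\cR\mid
  \ip{\bldy_1}{\bldx}\ge H_1-2\vartheta W\}\:, \]
  which depends only on $\bldy_1$.

  \emph{Step 1: $X$ is usually in $\cS$.}  By \eqref{eq:concentration},
  with probability $1-o(1)$ we have
  \begin{equation}\label{eq:typical}
    H_1=H+o(W)\:,\qquad h_{\cK}(\bldy)=H+o(W)\:,
  \end{equation}
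  and $h_{\cR}(\bldb_1)=W+o(W)$.  The Gaussian vector
  $\bldy_2-\vartheta\bldb_1$ is independent of $(\bldb_1,X)$ and has
  covariance at most $I$.  So
  $\ip{\bldy_2}{X}=\vartheta\ip{\bldb_1}{X}+o(W)$ with probability
  $1-o(1)$.  If in addition $X$ maximizes $\ip{\bldb_1}{\cdot}$, then
  \eqref{eq:tight} gives
  \begin{align*}
    \ip{\bldy_1}{X}&=\ip{\bldw}{X}+(1-\vartheta)W+o(W)\\
    &\ge H_1-\vartheta W-o(W)\:.
  \end{align*}
  Therefore, with probability at least $0.99-o(1)$,
  \begin{equation}\label{eq:step_one}
    X\in\cS\quad\text{and}\quad\ip{\bldy_2}{X}\ge\vartheta W/2\:.
  \end{equation}

  \emph{Step 2: $X$ usually has many neighbors in $\cS$.}  Call
  $\bldx\in\cS$ \emph{isolated} if
  $|\cS\cap\cN(\bldx)|<e^{\Lambda^2/64}$.  Fix $\bldy_1$, and give
  each isolated point $\bldx$ the mass
  \[ \nu(\bldx)\define\Pr\big[X=\bldx,\
  \ip{\bldy_2}{\bldx}\ge\vartheta W/2\ \big|\ \bldy_1\big]\:. \]
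  The Gaussian tail bound gives
  $\nu(\bldx)\le e^{-\vartheta W^2/8}=e^{-\Lambda^2/32}$.  Hence
  $\nu(\cN(\bldx))\le e^{-\Lambda^2/64}$ for every isolated $\bldx$.

  Suppose that $\nu$ has total mass at least $0.02$.  Discard the
  points at distance less than $\delta/4$ from $\bldm$.  By
  \eqref{eq:neighbor} they carry mass at most $e^{-\Lambda^2/64}$, so
  mass at least $0.01$ remains.  Normalize it and draw two independent
  points $\bldx,\bldx'$.  Again by \eqref{eq:neighbor}, the
  probability that $|\ip{\bldx-\bldm}{\bldx'-\bldm}|>\eta$ is at most
  $100e^{-\Lambda^2/64}\le e^{-\Lambda^2/100}$.

  Now take $\bldz=\bldy_1/\sqrt\vartheta$.  The definition of $\cS$
  says that each $\bldx\in\cS$ satisfies
  \[ \ip{\bldz}{\bldx-\bldm}\ge
  \E_{\bldg}\,h_{\cK-\bldm}(\bldz+\bldg)-\Lambda\:. \]
  We have thus contradicted Proposition~\ref{prop:orthogonal} for the
  set $\cK-\bldm\subseteq2\ball$.  So $\nu$ has mass less than $0.02$
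  for every $\bldy_1$.  Together with \eqref{eq:step_one}, this shows
  that with probability at least $0.97-o(1)$,
  \begin{equation}\label{eq:step_two}
    |\cS\cap\cN(X)|\ge e^{\Lambda^2/64}\:.
  \end{equation}

  \emph{Step 3: all of $\cS$ stays nearly optimal.}  If $\cS$ is
  nonempty, then
  $h_{\cK}(\bldy)\ge H_1-2\vartheta W+h_{\cS}(\bldy_2)$.  Taking the
  expectation given $\bldy_1$ shows that
  $\E[h_{\cS}(\bldy_2)\mid\bldy_1]\le2\vartheta W$.  By the symmetry
  of $\bldy_2$ and by \eqref{eq:concentration}, with probability
  $1-o(1)$ all $\bldx\in\cS$ satisfy
  $\ip{\bldy_2}{\bldx}\ge-3\vartheta W$.  In view of
  \eqref{eq:typical}, they then satisfy
  $\ip{\bldy}{\bldx}\ge H-6\vartheta W$.

  Using Lemma~\ref{lemma:drift}(b), put
  \[ \bldw'\define\bldw+\bldv\:,\qquad
  \bldy'\define\bldw'+\sqrt\tau\,\bldg'=\bldy-\blde\:. \]
  We have $\|\blde\|\le\vartheta W$ with probability at least $0.99$.
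  Hence, with probability at least $0.99-o(1)$, all $\bldx\in\cS$
  satisfy
  \begin{equation}\label{eq:step_three}
    H-7\vartheta W\le\ip{\bldy'}{\bldx}\le h_{\cK}(\bldy')
    \le H+2\vartheta W\:.
  \end{equation}

  \emph{Step 4: choice of $\cR'$.}  Divide $[H-9W,H+9W]$ into
  $\lceil18/\vartheta\rceil$ intervals of length at most
  $\vartheta W$.  For each of these intervals and each of the three
  balls forming $\cN(X)$, consider the set of $\bldx\in\cR$ that lie
  in the ball and have $\ip{\bldw'}{\bldx}$ in the interval.  Call the
  nonempty sets among these \emph{cells}.  There are at most
  $57/\vartheta$ cells.  They depend only on $(X,\bldv)$, so they are
  independent of $\bldg'$.

  Let $H'=\E[h_{\cK}(\bldy')\mid X,\bldv]$.  We apply
  \eqref{eq:concentration} to $\bldg'$, conditionally on $(X,\bldv)$.
  With probability $1-o(1)$,
  \begin{align}
    H'&\le h_{\cK}(\bldy')+\vartheta W\:,\label{eq:four_a}\\
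    |\ip{\bldg'}{\bldx}|&\le2W\quad\text{for all }\bldx\in\cR\:,
    \label{eq:four_b}\\
    h_{\cQ}(\bldg')&\le\width(\cQ)+\vartheta W
    \quad\text{for all cells }\cQ\:.\label{eq:four_c}
  \end{align}
  The events \eqref{eq:step_two}--\eqref{eq:four_c} hold together with
  positive probability.  Fix an outcome in which they do.

  By \eqref{eq:step_three} and \eqref{eq:four_b}, every point of
  $\cS\cap\cN(X)$ lies in a cell.  By \eqref{eq:step_two}, some cell
  $\cR'$ contains at least
  $(\vartheta/57)e^{\Lambda^2/64}\ge e^{\Lambda^2/100}$ points of
  $\cS$.  This cell has the required radius, and \eqref{eq:sudakov}
  gives
  \begin{equation}\label{eq:new_width}
    \width(\cR')\ge c_0\delta\Lambda/10\:.
  \end{equation}
  Since $\ln(s+2)=o(\Lambda^2)$, the set $\cR'$ satisfies
  \eqref{eq:tight_size}.

  Finally, take $\bldx\in\cR'\cap\cS$.  From \eqref{eq:step_three},
  \eqref{eq:four_a}, and \eqref{eq:four_c} we get
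  \begin{align*}
    H'&\le\ip{\bldy'}{\bldx}+10\vartheta W\\
    &\le\min_{\bldx'\in\cR'}\ip{\bldw'}{\bldx'}
    +\sqrt\tau\,\width(\cR')+12\vartheta W\:.
  \end{align*}
  Here $H'=\E_{\bldg}\,h_{\cK}(\bldw'+\sqrt\tau\,\bldg)$.  Divide by
  $\sqrt\tau$.  The last term becomes $6\sqrt\kappa\,\Lambda$, which
  is at most $\epsilon\,\width(\cR')$ by \eqref{eq:new_width} and the
  choice of $\kappa$.  So $\cR'$ satisfies \eqref{eq:tight} with the
  vector $\bldw'/\sqrt\tau$.
\end{IEEEproof}

The decrease $\eta^2$ does not depend on $\epsilon$, so the lemma can
be iterated.

\begin{theorem}\label{thm:width}
  For every $\delta\in(0,1]$ there is $\epsilon\in(0,1]$ such that the
  following holds in every dimension.  Let $\cK\subseteq\ball$ have
  size $s$, and let $\cR\subseteq\cK$ be $\delta$-separated with
  $\ln(s+2)\le\epsilon\,\width(\cR)^2$.  Then
  \[ \width(\cK)>(1+\epsilon)\,\width(\cR)\:. \]
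\end{theorem}

\begin{IEEEproof}
  Take $\eta$ from Lemma~\ref{lemma:descent}, and let
  $J=\lceil\eta^{-2}\rceil+1$.  Put $\epsilon_J=1$.  For
  $j=J,\dots,1$, let $\epsilon_{j-1}\le1$ be a number $\epsilon'$ that
  the lemma provides for $\epsilon_j$.  Let $\epsilon=\epsilon_0$.

  If the conclusion fails, then $\cR$ is $\epsilon_0$-tight with
  $\bldw=\bldzero$.  Applying the lemma $J$ times produces a set whose
  squared radius is at most $1-J\eta^2<0$, which is impossible.
\end{IEEEproof}


\section{Decoding Thresholds of Good Codes}\label{sec:thresholds}

We now apply Theorem~\ref{thm:width} to decision regions.  The first
result concerns a single codeword and an arbitrary convex subset of
its Voronoi cell.  It covers spherical codes as well as lattices and
other infinite codes.

\begin{theorem}\label{thm:region}
  For every $\delta\in(0,1]$ there is $\gamma>0$ with the following
  property.  Let $\sigma>0$, and let $\cC\subset\rr^n$ be a code with
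  \[ \Delta\ge\delta\cdot\min\{\diam\cC,\ \sigma\sqrt n\}\:. \]
  Put $\lambda=\Delta^2/\sigma^2$.  Let $\bldc\in\cC$, and let
  $\cD\subseteq\cV(\bldc)$ be a convex set of size $s$, where
  $\ln(s+n+2)\le\gamma\lambda$.  If
  \[ \Pr[\sigma\bldg\in\cD]>e^{-\gamma\lambda}\:, \]
  then ML decoding of $\bldc$ at noise level $(1+\gamma)\sigma$ fails
  with probability at most $2e^{-\gamma\lambda}$.
\end{theorem}

\begin{IEEEproof}
  We may assume that $\sigma=1$ and $\bldc=\bldzero$.  Let
  $t=\Delta/2$, so that $\lambda=4t^2$.  Take $\epsilon$ from
  Theorem~\ref{thm:width} for the separation $\delta^2/16$, and choose
  $0<\gamma\le\epsilon/32$ so small that
  \begin{equation}\label{eq:gamma}
    \frac{1+\sqrt{8\gamma}}{1+\epsilon}+\sqrt{8\gamma}
    \le\frac1{1+\gamma}\:.
  \end{equation}

  Map each nonzero codeword $\bldv$ to
  $\Delta\bldv/\|\bldv\|^2\in\ball$, and let $\cQ$ be the image.  Then
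  $\cV(\bldzero)=\{\bldz\mid h_{\cQ}(\bldz)\le t\}$, and ML decoding
  can fail on the noise vector $\bldz$ only if $h_{\cQ}(\bldz)\ge t$.
  Define
  \[ \cK\define\{\bldx\in\ball\mid\ip{\bldz}{\bldx}\le t
  \text{ for all }\bldz\in\cD\}\:. \]
  This set contains $\cQ$ and has size $s+n+2$, by
  Lemma~\ref{lemma:duality}(b).  We have $h_{\cK}(\bldg)\le t$ with
  probability greater than $e^{-\gamma\lambda}$, so
  \eqref{eq:concentration} gives
  \[ \width(\cK)\le t+\sqrt{2\gamma\lambda}=(1+\sqrt{8\gamma})\,t\:. \]

  Let $\cQ_1$ be the image of the codewords with
  $0<\|\bldv\|\le4\sqrt n$, and let $\cQ_2=\cQ\setminus\cQ_1$.  We
  claim that each nonempty $\cQ_i$ satisfies
  \begin{equation}\label{eq:width_Q}
    \width(\cQ_i)\le\frac{1+\sqrt{8\gamma}}{1+\epsilon}\,t\:.
  \end{equation}
  This is clear if $\width(\cQ_i)\le t/2$.  That settles $\cQ_2$,
  whose points have norm at most $t/(2\sqrt n)$.

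  The codewords defining $\cQ_1$ have norm at most $4\Delta/\delta$.
  The distance between the images of $\bldv$ and $\bldv'$ is
  $\Delta\|\bldv-\bldv'\|/(\|\bldv\|\|\bldv'\|)$, so $\cQ_1$ is
  $(\delta^2/16)$-separated.  If $\width(\cQ_1)>t/2$, then
  \[ \ln(s+n+4)\le2\gamma\lambda\le\epsilon\,\width(\cQ_1)^2\:, \]
  and Theorem~\ref{thm:width} gives \eqref{eq:width_Q}.

  By \eqref{eq:gamma} and \eqref{eq:width_Q}, we have
  $\width(\cQ_i)+\sqrt{2\gamma\lambda}\le t/(1+\gamma)$.  By
  \eqref{eq:concentration}, each of the two events
  $h_{\cQ_i}((1+\gamma)\bldg)\ge t$ therefore has probability at most
  $e^{-\gamma\lambda}$.
\end{IEEEproof}

For binary codes this gives the main result of the paper.

\begin{theorem}\label{thm:main}
  For every $\delta\in(0,1]$ there is $\gamma>0$ with the following
  property.  Let $\cC$ be a binary code, not necessarily linear, of
  length $n$ and minimum distance $d\ge\delta n$.  Let $\sigma>0$, and
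  let $\cK$ be a relaxation of $\cC$ of size $s$, where
  \[ \ln(s+n+3)\le\gamma n/\sigma^2\:. \]
  Then for every transmitted codeword at least one of the following
  holds:
  \begin{enumerate}
  \item[(a)] The convex decoder at noise level $\sigma$ succeeds with
    probability at most $e^{-\gamma n/\sigma^2}$.
  \item[(b)] ML decoding at noise level $(1+\gamma)\sigma$ fails with
    probability at most $2e^{-\gamma n/\sigma^2}$.
  \end{enumerate}
  In particular, every family of such codes with relaxations of size
  $2^{o(n)}$ satisfies
  \[ \sigma_{\ML}\ge(1+\gamma)\,\sigma_{\CD}\:. \]
\end{theorem}

\begin{IEEEproof}
  We have $\Delta\ge\sqrt\delta\,\diam\cC$ and
  $\lambda\ge4\delta n/\sigma^2$.  Let $\gamma_1$ be the constant of
  Theorem~\ref{thm:region} for $\sqrt\delta$, and let
  $\gamma=\delta\gamma_1$.  Applying that theorem to the decision
  region, which has size $s+1$, gives the alternative between (a) and
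  (b).

  Now fix $\sigma$ and suppose that the average success probability of
  the convex decoder tends to $1$.  Then (a) holds for only a
  vanishing fraction of the codewords.  So the average ML failure
  probability at noise level $(1+\gamma)\sigma$ tends to $0$.
\end{IEEEproof}

For an asymptotically good family, convex decoding thus loses at least
$20\log_{10}(1+\gamma)$~dB against ML decoding of the same code.  It
also stays at least this far from the Shannon limit.

A parity-check matrix with redundant rows may have more rows than
Theorem~\ref{thm:main} allows.  However, rows of large weight have
little effect on the fundamental polytope, as was already exploited in
\cite{VK-threshold, ZSF}.  This lets us remove the restriction on the
size.

\begin{corollary}\label{cor:all_checks}
  For every $\delta\in(0,1]$ there is $\gamma'>0$ such that the
  following holds.  Consider a family of binary linear codes with
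  $d\ge\delta n$ and with no coordinate that is zero in all codewords.
  Then LP decoding satisfies
  $\sigma_{\ML}\ge(1+\gamma')\,\sigma_{\CD}$ for every choice of
  parity-check matrices, with any number of rows.
\end{corollary}

\begin{IEEEproof}
  Fix $\theta\in(0,1/2]$.  Given $\bH$, let $\cP'$ be the fundamental
  polytope of its rows of weight less than $2/\theta$.  This polytope
  has size polynomial in $n$.  It contains the origin, which is the
  average of the codewords.

  In $0/1$ coordinates, the constraint of a row says that, on the
  support of the row, the $\ell_1$-distance to every odd-weight word
  is at least $1$ \cite{FWK}.  The points of $(1-\theta)\cP'$ have
  $0/1$ coordinates in $[\theta/2,1-\theta/2]$, so they satisfy this
  for all rows of weight at least $2/\theta$.  Hence
  $(1-\theta)\cP'\subseteq\cP(\bH)$.

  Suppose that LP decoding with $\bH$ succeeds on $\bldy=\bldc+\bldz$
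  and that $\ip{\bldy}{\bldc}\le2n$.  The latter has probability
  tending to $1$ at any fixed noise level.  Then
  $(1-\theta)h_{\cP'}(\bldy)\le\ip{\bldy}{\bldc}$, so $\bldz$ lies in
  \[ \cD'\define\{\bldz\mid h_{\cP'}(\bldc+\bldz)\le
  \ip{\bldc+\bldz}{\bldc}+4\theta n\}\:. \]
  This set has polynomial size by Lemma~\ref{lemma:duality}(b).  For
  $\bldz\in\cD'$ and nonzero $\bldv\in\cC-\bldc$ we have
  \[ \ip{\bldz}{\bldv}\le\|\bldv\|^2/2+4\theta n
  \le(1+2\theta/\delta)\,\|\bldv\|^2/2\:. \]
  So $\cD'/(1+2\theta/\delta)\subseteq\cV(\bldc)$.

  If LP decoding is reliable at noise level $\sigma$, apply
  Theorem~\ref{thm:region} to this scaled set at noise level
  $\sigma/(1+2\theta/\delta)$.  With $\gamma_1$ as in the previous
  proof, ML decoding is reliable at noise level
  $\sigma(1+\gamma_1)/(1+2\theta/\delta)$.  It remains to choose
  $\theta<\delta\gamma_1/2$.
\end{IEEEproof}

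So if one defines a pseudocodeword redundancy by asking for the ML
threshold in place of the minimum distance, then it is infinite for
every asymptotically good family of this kind.

\begin{example}\label{exa:product}
  The assumption on the distance cannot be dropped.  Take a code of
  length $\ell=\lceil\ln^2n\rceil$ and fixed rate, from a sequence
  whose error probability is exponentially small in $\ell$ at every
  noise level below the Shannon limit.  The direct product of about
  $n/\ell$ copies is reliable at the same noise levels.  Its convex
  hull has size at most $n2^\ell=2^{o(n)}$, and for this relaxation
  $\sigma_{\CD}=\sigma_{\ML}$.
\end{example}

\begin{remark}
  The constant $\gamma$ given by the proof is extremely small, since
  each use of Lemma~\ref{lemma:descent} costs an exponential.  We have
  not determined its true dependence on $\delta$.  The proof also uses
  the Gaussian law of the noise in an essential way, and we leave the
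  corresponding statement for the BSC open.  Finally, the results
  concern decoders that optimize the ML objective over a fixed convex
  set.  They say nothing about decoders that alter the objective or
  process the optimizer further.
\end{remark}


\section{Polytopes and Lattices}\label{sec:polytopes}

We close with two consequences for exact descriptions.

\begin{corollary}\label{cor:polytope}
  For every $\delta\in(0,1]$ there is $c>0$ such that the following
  holds in every dimension.  If $\cR\subseteq\ball$ is
  $\delta$-separated and $\conv(\cR)$ has size $s$, then
  $s+2>|\cR|^c$.
\end{corollary}

\begin{IEEEproof}
  A set and its convex hull have the same width.  So
  Theorem~\ref{thm:width} gives $\ln(s+2)>\epsilon\,\width(\cR)^2$,
  and the claim follows from \eqref{eq:sudakov}.
\end{IEEEproof}

\begin{example}
  There are $2^{(1/2+o(1))m^2}$ pure stabilizer states on $m$ qubits,
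  and distinct ones have squared overlap at most $1/2$ \cite{AG}.
  Their density matrices are therefore $1$-separated unit vectors in
  the Frobenius norm.  By Corollary~\ref{cor:polytope}, the least size
  of the stabilizer polytope is $2^{\Theta(m^2)}$, which is
  superpolynomial in its dimension $4^m-1$.
\end{example}

Schymura, Seidel, and Weltge \cite{SSW} constructed an $n$-dimensional
lattice whose Voronoi cell needs $2^{\Omega(n/\log n)}$ inequalities
in any linear description with auxiliary variables.
Theorem~\ref{thm:region} gives an exponential bound for every dense
lattice.

\begin{corollary}\label{cor:lattice}
  For every $\alpha\in(0,1]$ there is $c>0$ such that the following
  holds for $n\ge2$.  If a full-rank lattice in $\rr^n$ has packing
  density at least $\alpha^n$ and its Voronoi cell $\cV$ has size $s$,
  then $s+n+2>e^{cn}$.
\end{corollary}

\begin{IEEEproof}
  Choose $\sigma$ with $\Pr[\sigma\bldg\in\cV]=1/2$.  The unit ball
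  has volume at most $(2\pi e/n)^{n/2}$, so the density assumption
  gives
  \[ \frac12\le\frac{\operatorname{vol}(\cV)}{(2\pi\sigma^2)^{n/2}}
  \le\Big(\frac{\sqrt e\,\Delta}{2\alpha\sigma\sqrt n}\Big)^n. \]
  Hence $\Delta\ge(\alpha/2)\,\sigma\sqrt n$ and
  $\lambda\ge\alpha^2n/4$.  Take $\gamma$ from
  Theorem~\ref{thm:region} with $\delta=\alpha/2$.

  If $\ln(s+n+2)\le\gamma\lambda$, then $e^{-\gamma\lambda}\le1/5$.
  The theorem with $\cD=\cV$ then bounds the ML failure probability at
  noise level $(1+\gamma)\sigma$ by $2/5$.  But this probability is
  already $1/2$ at noise level $\sigma$.  So the claim holds with
  $c=\gamma\alpha^2/4$.
\end{IEEEproof}

Lattices of density at least $2^{-n}$ exist by the Minkowski--Hlawka
theorem, and every lattice Voronoi cell has fewer than $2^{n+1}$
facets.  The bound is therefore optimal up to the constant in the
exponent.


\end{document}
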